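\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[french,english]{babel}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\Diff}{\operatorname{Diff}(\mathbb C,0)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Smooth conjugacy of Cremer germs]{Smooth and holomorphic conjugacy
for Cremer germs and irrational saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}
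\subjclass[2020]{Primary 37F50, 32S65; Secondary 37C15, 26E10, 30C62}
\keywords{Cremer germs; smooth conjugacy; hedgehogs; holomorphic foliations;
Denjoy--Carleman classes}

\begin{document}
\maketitle

\selectlanguage{french}
\begin{abstract}
Soit $f$ un germe holomorphe non lin\'earisable en un point fixe indiff\'erent
irrationnel. Nous montrons que sa classe de conjugaison $C^\infty$ contient un
continuum de classes de conjugaison holomorphe. Ceci reste vrai dans une classe
de Denjoy--Carleman si et seulement si celle-ci n'est pas quasi-analytique. Nous
en d\'eduisons que l'\'equivalence $C^\infty$ des germes de feuilletages
holomorphes de $(\mathbb C^2,0)$ n'entra\^{\i}ne pas leur \'equivalence
holomorphe ou antiholomorphe.
\end{abstract}

\selectlanguage{english}
\begin{abstract}
Let $f$ be a non-linearizable holomorphic germ with an irrationally indifferent
fixed point. We prove that the $C^\infty$ conjugacy class of $f$ contains a
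continuum of holomorphic conjugacy classes. The same holds for conjugacy in a
Denjoy--Carleman class if and only if the class is not quasianalytic. As a
consequence, every non-linearizable irrational saddle in $(\mathbb C^2,0)$ is
$C^\infty$ equivalent to a continuum of holomorphic foliations, no two of which
are holomorphically or antiholomorphically equivalent.
\end{abstract}

\tableofcontents

\section{Introduction}

The group $\Diff$ of germs of holomorphic diffeomorphisms fixing $0\in\C$ has
been studied under formal, topological, quasiconformal, smooth and holomorphic
conjugacy, see, {\sl e.g.}, \cite{AR,B,J,MR,PM,Y}. Through the holonomy of a
separatrix, these problems also govern the classification of saddle
singularities of holomorphic foliations in dimension two \cite{MM,MR,PMY}.

In this theory a smooth conjugacy usually carries as much information as a
holomorphic one. For linearizable germs this is elementary. For parabolic germs,
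whose holomorphic classes form an infinite dimensional space, it is a theorem of
Martinet and Ramis \cite[Ch.~III, \S5]{MR}: every $C^1$ conjugacy is holomorphic
or antiholomorphic (see also Ahern and Rosay \cite{AR}). Rigidity theorems for
groups of germs can be found in \cite{N,T}, and several holomorphic invariants
of foliations have been shown to be smooth invariants by Rosas \cite{R} and by
Mol and Rosas \cite{MoR}.

These results leave out one class of germs. A germ $f\in\Diff$ is a {\sl Cremer
germ} if $f'(0)=e^{2\pi i\alpha}$ with $\alpha\in\R\setminus\Q$ and $f$ is not
holomorphically linearizable. By Yoccoz \cite{Y}, $e^{2\pi i\alpha}z+z^2$ is an
example whenever $\alpha$ is not a Brjuno number, and for such $\alpha$ there
are uncountably many holomorphic classes. On the side of rigidity, it is known
that {\sl real-analytically} conjugate germs are holomorphically or
antiholomorphically conjugate, see Ito and Sc\'ardua \cite[Lemma~7.1]{IS}. On
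the side of flexibility, Biswas \cite{B} constructed non-trivial {\sl
quasiconformal} deformations of those Cremer germs whose fixed point is a limit
of repelling cycles. His deformations move the multipliers of the cycles, which
a $C^1$ conjugacy cannot do. As far as we know, it has not been decided for any
Cremer germ whether its smooth class is larger than its holomorphic class, up to
complex conjugation.

In this paper we decide this question for all Cremer germs, and we find the
regularity at which the answer changes.

Regularity between $C^\infty$ and real-analytic is measured by the
Denjoy--Carleman classes $C^M$, whose definition is recalled in
Section~\ref{prel}. Such a class is {\sl quasianalytic} if its elements are
locally determined by their Taylor series. For instance, the Gevrey classes of
order greater than $1$ are not quasianalytic. All conjugacies below are germs of
diffeomorphisms fixing the origin. Our main result is the following.

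\begin{theorem}\label{main}
Let $f$ be a Cremer germ and let $C^M$ be a Denjoy--Carleman class. If $C^M$ is
not quasianalytic, then there is a subset $\mathcal C\subset\Diff$, with the
cardinality of the continuum, such that
\begin{enumerate}
\item every element of $\mathcal C$ is conjugate to $f$ by an orientation
preserving diffeomorphism of class $C^M$, in particular of class $C^\infty$;
\item no two distinct elements of $\mathcal C$ are conjugate by a holomorphic,
antiholomorphic or real-analytic diffeomorphism;
\item no element of $\mathcal C$ is holomorphically conjugate to the germ of a
rational map at a fixed point.
\end{enumerate}
Moreover, the elements of $\mathcal C$ can be taken arbitrarily close to $f$ on
a fixed disc.

If $C^M$ is quasianalytic, then every $C^M$ conjugacy between $f$ and an element
of $\Diff$ is holomorphic or antiholomorphic.
\end{theorem}

No assumption is made on the rotation number or on the periodic orbits of $f$.
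Let us call $f\in\Diff$ {\sl smoothly rigid} if every $g\in\Diff$ which is
$C^\infty$ conjugate to $f$ is holomorphically or antiholomorphically conjugate
to $f$. Together with the theorem of Martinet and Ramis, Theorem~\ref{main}
gives a complete answer in one variable:

\begin{corollary}\label{rigid}
A germ $f\in\Diff$ is smoothly rigid if and only if it is not a Cremer germ.
\end{corollary}

A germ of holomorphic foliation of $(\C^2,0)$ is an {\sl irrational saddle} if
it is generated by a vector field whose linear part has eigenvalues $1$ and
$-\alpha$, with $\alpha>0$ irrational. Two germs of foliations are {\sl
equivalent} in a given regularity if a germ of diffeomorphism with that
regularity maps leaves to leaves. The next theorem shows that smooth equivalence
of plane holomorphic foliations does not imply holomorphic equivalence, even up
to complex conjugation.

\begin{theorem}\label{mainsaddle}
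Every non-linearizable irrational saddle $\mathcal F$ is $C^\infty$ equivalent
to a continuum of saddles with the same eigenvalues, no two of which are
holomorphically, antiholomorphically or real-analytically equivalent. The smooth
equivalences can be chosen to conjugate the complex-time flows of suitable
generators.
\end{theorem}

The quasianalytic part of Theorem~\ref{main} is proved in Section~\ref{flat}.
The other part follows the scheme of Sullivan's theorem on wandering domains
\cite{S}, which is also behind \cite{B}: one spreads a Beltrami coefficient
along the orbit of a disc and compares dimensions. Two ingredients are needed to
carry this out smoothly for an arbitrary Cremer germ.

The first is the existence of orbits which come arbitrarily close to $0$ and
leave a fixed disc in both time directions. We obtain them in
Section~\ref{deform} from the action of $f$ on the prime ends of a hedgehog of
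P\'erez-Marco \cite{PM}. Along such an orbit a coefficient has to be spread over
finitely many discs only, so it stays smooth.

The second replaces the finite dimensionality of the space of rational maps. The
centralizer of a Cremer germ can be uncountable, and we must exclude that it
absorbs the deformations. In Section~\ref{count} we prove that bounded families
of holomorphic conjugacies have finite box dimension. Theorem~\ref{main} and
Corollary~\ref{rigid} are then proved in Section~\ref{nontrivial}.

In Section~\ref{saddles} we extend smooth conjugacies of holonomies across the
separatrices of a saddle, and prove Theorem~\ref{mainsaddle}.

\section{Preliminaries}\label{prel}

We write $\D_r=\{z\in\C:|z|<r\}$, $\de=\de/\de z$ and $\db=\de/\de\bar z$. The
supremum of $|u|$ on a set $E$ is denoted by $\|u\|_E$. A smooth function is
{\sl flat} at a point if it vanishes there with all its derivatives.

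\subsection{Germs and hedgehogs}

Let $f\in\Diff$ with $|f'(0)|=1$. We shall use the classical fact that $f$ is
holomorphically linearizable if and only if it maps some bounded neighborhood of
$0$ into itself. In particular, a germ with an indifferent fixed point which is
topologically conjugate to a linearizable one with an indifferent fixed point is
itself linearizable.

\begin{theorem}\cite[Theorems 1 and 2]{PM}\label{hedgehog}
Let $f\in\Diff$ have multiplier $e^{2\pi i\alpha}$, $\alpha\in\R\setminus\Q$.
Assume that $f$ and $f^{-1}$ are univalent in a neighborhood of
$\overline{\D_R}$. Then there is a compact connected set
$K\subset\overline{\D_R}$ with connected complement such that $0\in K$,
$K\cap\de\D_R\neq\emptyset$ and $f(K)=K=f^{-1}(K)$.

Moreover, if $\Psi:\widehat\C\setminus\overline{\D_1}\to\widehat\C\setminus K$
is a conformal map fixing $\infty$, then $\Psi^{-1}\circ f\circ\Psi$ extends
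holomorphically across $\de\D_1$, where it induces an analytic circle
diffeomorphism with rotation number $\alpha$.
\end{theorem}

If $f$ is a Cremer germ, $K$ is called a {\sl hedgehog}. In this case
$0\in\de K$, for otherwise $K$ would be a bounded invariant neighborhood of $0$.

\subsection{Denjoy--Carleman classes}

A {\sl weight sequence} is a sequence $M_k=k!\,m_k$, $k\geq0$, of positive
numbers such that, for some constant $C$,
\begin{equation}\label{weight}
m_0=m_1=1,\qquad m_k^2\leq m_{k-1}m_{k+1},\qquad m_{k+1}\leq C^{k}m_k
\qquad(k\geq1).
\end{equation}
A smooth function $u$ on an open subset of $\C=\R^2$ is of class $C^M$ if for
every compact subset $E$ there are $C_0,A>0$ such that
\[
\|D^\gamma u\|_E\leq C_0A^{|\gamma|}M_{|\gamma|}
\]
for all multi-indices $\gamma$. It is of class $C^{(M)}$ if such an estimate
holds for every $A>0$, with $C_0$ depending on $A$ and $E$. The choice $m_k=1$
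gives for $C^M$ the real-analytic functions, and $m_k=(k!)^{s-1}$ gives the
Gevrey class of order $s$.

We use the following standard facts, see \cite{BM,Ko,RS}.
\begin{itemize}
\item The class $C^M$ is stable under products, derivatives, composition, and
inversion of diffeomorphisms.
\item By the Denjoy--Carleman theorem, $C^M$ is quasianalytic if and only if
$\sum_k M_k/M_{k+1}=\infty$.
\item If $C^M$ is not quasianalytic, then $C^{(M)}$ is an algebra which contains
the real-analytic functions and is stable under real-analytic changes of
variable. It also contains non-zero non-negative functions supported in any
given disc.
\end{itemize}

It is convenient to work in a weighted Fourier algebra of Beurling's type. Set
$W(r):=\sum_{k\geq0}r^k/M_k$. Let $\mathcal A$ be the space of functions
$u(x)=\int_{\R^2}e^{i\langle x,\xi\rangle}\hat u(\xi)\,d\xi$ such that
\[
\|u\|:=\int_{\R^2}|\hat u(\xi)|\,W(|\xi|)\,d\xi<\infty.
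\]
It is a separable Banach space.

\begin{lemma}\label{algebra}
For $u,v\in\mathcal A$ we have $\|uv\|\leq\|u\|\,\|v\|$ and
$\|D^\gamma u\|_\C\leq M_{|\gamma|}\|u\|$. Every compactly supported function of
class $C^{(M)}$ belongs to $\mathcal A$.
\end{lemma}

\begin{proof}
By \eqref{weight}, $m_{j+k}\geq m_jm_k$. Hence
\[
W(r+s)=\sum_{j,k\geq0}\frac{r^js^k}{j!\,k!\,m_{j+k}}\leq W(r)W(s).
\]
Since $W$ is increasing and $\widehat{uv}=\hat u*\hat v$, the first inequality
follows. The second follows from $r^k\leq M_kW(r)$.

Let $u$ be compactly supported and of class $C^{(M)}$. Integration by parts
gives, for every $A>0$, a constant $C_A$ such that
$|\xi|^k|\hat u(\xi)|\leq C_AA^kM_k$ for all $k$ and $\xi$. By \eqref{weight},
$M_{k+3}/M_k$ grows at most exponentially. Taking $A$ small we get
$(1+|\xi|^3)|\xi|^k|\hat u(\xi)|\leq C'2^{-k}M_k$. Therefore
$|\hat u(\xi)|W(|\xi|)\leq 2C'/(1+|\xi|^3)$, which is integrable.
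\end{proof}

\subsection{The Beltrami equation}

The usual solution of the Beltrami equation by a Neumann series
\cite[Ch.~V]{Ah} can be carried out in $\mathcal A$.

\begin{lemma}\label{beltrami}
To every compactly supported $\mu\in\mathcal A$ with $\|\mu\|\leq1/5$ one can
associate an orientation preserving $C^M$ diffeomorphism $h_\mu$ of $\C$ such
that $h_\mu(0)=0$, $\db h_\mu=\mu\,\de h_\mu$, and
\begin{equation}\label{bilip}
\tfrac12|z-w|\leq|h_\mu(z)-h_\mu(w)|\leq\tfrac32|z-w|,\qquad z,w\in\C.
\end{equation}
Moreover $h_0=\mathrm{id}$, and if $\mu_i\to\mu$ in $\mathcal A$, then
$Dh_{\mu_i}\to Dh_\mu$ uniformly on $\C$.
\end{lemma}

\begin{proof}
The Beurling transform $S$ is a Fourier multiplier of modulus one, hence an
isometry of $\mathcal A$. The series $\rho:=\mu+\mu S\mu+\mu S(\mu S\mu)+\cdots$
thus converges in $\mathcal A$ and depends continuously on $\mu$. It satisfies
$\|\rho\|\leq1/4$ and $\rho=\mu(1+S\rho)$. In particular $\rho$ has compact
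support, and its Cauchy transform $T\rho$ satisfies $\db T\rho=\rho$ and
$\de T\rho=S\rho$. Set
\[
h_\mu(z):=z+T\rho(z)-T\rho(0).
\]
Then $\db h_\mu=\rho=\mu\,\de h_\mu$. By Lemma~\ref{algebra}, $h_\mu$ is of
class $C^M$, and the operator norm of $Dh_\mu-I$ is at most
$|S\rho|+|\rho|\leq1/2$ at every point. Hence $h_\mu$ is an orientation
preserving diffeomorphism of $\C$ satisfying \eqref{bilip}. The last assertions
follow from the formulas for $\de h_\mu$ and $\db h_\mu$.
\end{proof}

If $f$ is univalent, the pull-back of a coefficient $\mu$ is
\[
f^*\mu:=(\mu\circ f)\,\overline{f'}/f'.
\]
Let $h$ be an orientation preserving diffeomorphism and $\mu=\db h/\de h$. By
the chain rule, $h\circ f\circ h^{-1}$ is holomorphic if and only if
$f^*\mu=\mu$.

\section{Smooth conjugacies at the fixed point}\label{flat}

We first show that a smooth conjugacy between Cremer germs is conformal to
infinite order at the origin.

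\begin{proposition}\label{flatness}
Let $f$ be a Cremer germ, let $g\in\Diff$, and let $h$ be a germ of $C^\infty$
diffeomorphism such that $h\circ f=g\circ h$. If $h$ preserves the orientation,
then $\db h$ is flat at $0$. Otherwise, $\de h$ is flat at $0$.
\end{proposition}

\begin{proof}
Replacing $h$ by $\bar h$ and $g$ by $z\mapsto\overline{g(\bar z)}$ if
necessary, we can assume that $h$ preserves the orientation. Then
$\mu:=\db h/\de h$ is smooth and $f^*\mu=\mu$. Let $\lambda:=f'(0)$.

Suppose that $\mu$ is not flat at $0$. Let $P$ be the first non-zero homogeneous
term of its Taylor series, and let $k$ be its degree. From $f^*\mu=\mu$ we get
$P(\lambda z)=\lambda^2P(z)$. Since $\lambda$ is not a root of unity, only
monomials $z^j\bar z^{\,l}$ with $j-l=2$ can occur in $P$. Hence $k\geq2$ and $P$
is a single monomial. Thus there are $c,r>0$ such that
\[
|\mu(z)|\geq c|z|^k\ \text{ on }\D_{2r},\qquad f(\D_r)\subset\D_{2r},\qquad
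|\mu|\circ f=|\mu|\ \text{ on }\D_r.
\]
Then $V:=\{z\in\D_r:|\mu(z)|<cr^k\}$ is a bounded neighborhood of $0$ and
$f(V)\subset V$. So $f$ is linearizable, a contradiction.
\end{proof}

If $h$ is of class $C^M$, so are $\db h$ and $\de h$. Therefore we have:

\begin{corollary}\label{quasian}
Let $C^M$ be quasianalytic. Every $C^M$ conjugacy between a Cremer germ and an
element of $\Diff$ is holomorphic or antiholomorphic. In particular, this holds
for real-analytic conjugacies.
\end{corollary}

\section{Smooth deformations of a Cremer germ}\label{deform}

In this section and in the next two, $f$ is a fixed Cremer germ with multiplier
$\lambda$, and $C^M$ is not quasianalytic. After conjugating by a homothety, we
can assume that $f$ and $f^{-1}$ are univalent on $\D_8$ and
\begin{equation}\label{normal}
|f(z)|\leq2|z|,\qquad |f^{-1}(z)|\leq2|z|,\qquad z\in\D_8.
\end{equation}
Let $K\subset\overline{\D_3}$ be a hedgehog given by Theorem~\ref{hedgehog} with
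$R=3$.

\subsection{Orbits which leave in both directions}

P\'erez-Marco \cite{PM} proved that almost every point of a hedgehog, with
respect to harmonic measure, has a dense orbit in its boundary. We need this for
the two half-orbits separately, so we recall the argument.

\begin{lemma}\label{dense}
There is a point of $\de K$ whose forward orbit and whose backward orbit are
both dense in $\de K$.
\end{lemma}

\begin{proof}
Let $\Psi$ be as in Theorem~\ref{hedgehog}, and let $g$ be the induced circle
diffeomorphism. The angular limit $\Psi^*(\zeta)\in\de K$ exists for almost
every $\zeta\in\de\D_1$. Since $g$ is conformal near the circle,
$\Psi^*\circ g=f\circ\Psi^*$ almost everywhere.

By the theorem of Herman and Katok \cite[Ch.~VII]{H}, a $C^2$ circle
diffeomorphism with irrational rotation number is ergodic for Lebesgue measure.
An invertible ergodic non-singular transformation of a non-atomic measure space
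is conservative, and almost every forward orbit then visits any given set of
positive measure infinitely often \cite[\S1.2]{Aa}. This applies to $g$ and to
$g^{-1}$.

The support of the harmonic measure of a simply connected domain is its whole
boundary. Thus $(\Psi^*)^{-1}(O)$ has positive measure for every non-empty
relatively open set $O\subset\de K$. Letting $O$ run through a countable basis,
we see that $\Psi^*(\zeta)$ has the required property for almost every $\zeta$.
\end{proof}

\begin{lemma}\label{discs}
Let $0<r_0<1$. There exist $r\in(0,r_0)$, a closed disc $B\subset\D_r$ and
integers $n_-<0<n_+$ such that the iterates $f^n$, $n_-\leq n\leq n_+$, are
defined and univalent near $B$, and the sets $B_n:=f^n(B)$ satisfy:
\begin{enumerate}
\item they are pairwise disjoint and contained in
$\D_4\setminus(\{0\}\cup\de\D_r)$;
\item $B_{n_-}$ and $B_{n_+}$ do not meet $\overline{\D_2}$.
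\end{enumerate}
\end{lemma}

\begin{proof}
The set $\de K$ is infinite, contains $0$ and meets $\de\D_3$. Hence the orbit
given by Lemma~\ref{dense} is not periodic, and it contains a point $z_0$ with
$0<|z_0|<r_0$. Both half-orbits of $z_0$ are still dense, because $\de K$ has no
isolated points. So there are $n_-<0<n_+$ with $|f^{n_\pm}(z_0)|>2$. The points
$f^n(z_0)$, $n_-\leq n\leq n_+$, are distinct and lie in
$\overline{\D_3}\setminus\{0\}$. Choose $r\in(|z_0|,r_0)$ different from their
moduli, and let $B$ be a small enough disc centered at $z_0$.
\end{proof}

\subsection{The space of deformations}

Let $\mathcal E_0$ be the vector space of those $\mu\in\mathcal A$ which are
supported in $\overline{\D_4}$, vanish in some neighborhood of $0$, and satisfy
\begin{equation}\label{invariance}
f^*\mu=\mu\quad\text{on }\D_1.
\end{equation}
Let $\mathcal E$ be the closure of $\mathcal E_0$ in $\mathcal A$, and let
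$\mathcal B:=\{\mu\in\mathcal E:\|\mu\|<1/5\}$. The elements of $\mathcal E$ are
supported in $\overline{\D_4}$, vanish at $0$ and satisfy \eqref{invariance}.
For $\mu\in\mathcal B$ we set
\[
f_\mu:=h_\mu\circ f\circ h_\mu^{-1}.
\]
By Lemma~\ref{beltrami}, $f_\mu$ is holomorphic on $\D_{1/2}\subset
h_\mu(\D_1)$, we have $f_0=f$, and $\mu\mapsto f_\mu$ is continuous for uniform
convergence on $\D_{1/2}$. Since $\mu(0)=0$, the differential $Dh_\mu(0)$ is
complex linear, and so $f_\mu'(0)=\lambda$.

The next lemma shows that $\mathcal E_0$ is large.

\begin{lemma}\label{spread}
Let $B$ and $B_n$ be as in Lemma~\ref{discs}. Let $\nu$ be a function of class
$C^{(M)}$ with compact support in the interior of $B$. Define
$\sigma:=(f^{-n})^*\nu$ on $B_n$, for $n_-\leq n\leq n_+$, and $\sigma:=0$
elsewhere. Then $\sigma\in\mathcal E_0$.
\end{lemma}

\begin{proof}
The function $\sigma$ is of class $C^{(M)}$ and has compact support in
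$\D_4\setminus\{0\}$. Hence $\sigma\in\mathcal A$ by Lemma~\ref{algebra}.

Let $z\in\D_1$. By \eqref{normal} and Lemma~\ref{discs}(2), $z\notin B_{n_+}$
and $f(z)\notin B_{n_-}$. Since $f$ is injective, there are only two
possibilities. Either $z\in B_n$ and $f(z)\in B_{n+1}$ for some
$n_-\leq n<n_+$, or neither $z$ nor $f(z)$ belongs to $\bigcup_nB_n$. In the
first case $f^*\sigma(z)=\sigma(z)$ by the chain rule. In the second case both
sides vanish.
\end{proof}

Note that for $\mu\in\mathcal E_0\cap\mathcal B$ the map $h_\mu$ is holomorphic
near $0$, so the germ $f_\mu$ is holomorphically conjugate to $f$. New
holomorphic classes appear only in the closure of $\mathcal E_0$.

\section{The size of families of holomorphic conjugacies}\label{count}

\begin{definition}
A {\sl polynomial family} is a family of germs
\[
g_a(z)=\lambda z+\sum_{n\geq2}p_n(a)z^n,\qquad a\in\C^q,
\]
where $q\geq0$ and each $p_n$ is a polynomial of degree at most $n-1$.
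\end{definition}

\begin{example}\label{families}
A single germ with multiplier $\lambda$ is a polynomial family, with $q=0$. For
every $l\geq1$, the rational maps
\begin{equation}\label{rational}
g_a(z)=\lambda z\,\frac{1+a_1z+\dots+a_lz^l}{1+a_{l+1}z+\dots+a_{2l}z^l},
\qquad a\in\C^{2l},
\end{equation}
form a polynomial family.
\end{example}

\begin{lemma}\label{coeff}
Let $(g_a)$ be a polynomial family. There are polynomials $P_n$ on
$\C^q\times\C$, with $\deg P_n\leq2n$, such that every holomorphic germ $\theta$
with $\theta(0)=0$ and $\theta\circ f=g_a\circ\theta$ has Taylor series
$\sum_{n\geq1}P_n(a,\theta'(0))z^n$.
\end{lemma}

\begin{proof}
Let $L_a(z)=\sum_{n\geq1}\ell_n(a)z^n$, with $\ell_1=1$, be the formal solution
of $g_a(L_a(z))=L_a(\lambda z)$. For $n\geq2$,
\[
(\lambda^n-\lambda)\ell_n=\sum_{k=2}^np_k\sum_{j_1+\dots+j_k=n}
\ell_{j_1}\cdots\ell_{j_k}.
\]
By induction, $\ell_n$ is a polynomial of degree at most $n-1$. Let $L$ be the
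corresponding formal series for $f$. Then $L_a^{-1}\circ\theta\circ L$ commutes
with $z\mapsto\lambda z$, so it equals $z\mapsto cz$ with $c=\theta'(0)$. Hence
$\theta=\sum_k\ell_k(a)c^k(L^{-1}(z))^k$, and only the terms with $k\leq n$
contribute to the coefficient of $z^n$.
\end{proof}

The coefficients of $P_n$ involve small divisors, and we have no useful bound on
them. The following estimate uses only the degrees. We need a classical fact on
algebraic sets, see \cite[Ch.~3]{C}. Let $Z\subset\C^N$ be an algebraic set of
pure dimension $p$, and let $\mathbb B(w,R)$ be the Euclidean ball of center $w$
and radius $R$. Then
\begin{equation}\label{lelong}
\begin{aligned}
\operatorname{vol}_{2p}\bigl(Z\cap\mathbb B(w,R)\bigr)
&\geq\frac{\pi^p}{p!}R^{2p}&&\text{for }w\in Z,\\
\operatorname{vol}_{2p}\bigl(Z\cap\mathbb B(w,R)\bigr)
&\leq\deg Z\cdot\frac{\pi^p}{p!}R^{2p}&&\text{for }w\in\C^N.
\end{aligned}
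\end{equation}
We say that a set of functions is {\sl $\delta$-separated on $\Gamma$} if
$\|\theta-\tilde\theta\|_\Gamma\geq\delta$ for any two distinct elements
$\theta,\tilde\theta$ of the set.

\begin{proposition}\label{entropy}
Let $G$ be a bounded domain containing $0$, let $\Gamma\subset G$ be compact,
and let $(g_a)_{a\in\C^q}$ be a polynomial family. For $Q>0$, let $\Theta_Q$ be
the set of holomorphic functions $\theta$ on $G$ such that $\|\theta\|_G\leq Q$,
$\theta(0)=0$, and $\theta\circ f=g_a\circ\theta$ near $0$ for some $a$.

Then there is $s>0$, depending only on $G$, $\Gamma$ and $q$, such that a subset
of $\Theta_Q$ which is $\delta$-separated on $\Gamma$ has at most
$O(\delta^{-s})$ elements as $\delta\to0$.
\end{proposition}

\begin{proof}
Fix $\rho>0$ with $\overline{\D_{4\rho}}\subset G$. By the two-constants
theorem, there is $\kappa\in(0,1)$ such that
$\|u\|_\Gamma\leq\|u\|_{\D_\rho}^\kappa$ for every holomorphic $u$ with
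$\|u\|_G\leq1$. Let $\delta\leq2Q$ and set
\[
\varepsilon:=(\delta/2Q)^{1/\kappa},\qquad N:=\lceil1/\varepsilon\rceil.
\]
Then $4^{-N}\leq\varepsilon$ and $2N\leq4/\varepsilon$.

For $\theta=\sum_n\theta_nz^n\in\Theta_Q$, Cauchy's estimates give
$|\theta_n|\leq Q(4\rho)^{-n}$. So the point
\[
J(\theta):=\bigl(\theta_n(2\rho)^n/Q\bigr)_{1\leq n\leq N}\in\C^N
\]
lies in the unit ball. Let $\theta,\tilde\theta\in\Theta_Q$ satisfy
$\|\theta-\tilde\theta\|_\Gamma\geq\delta$. Applying the two-constants
inequality to $(\theta-\tilde\theta)/2Q$, and splitting the Taylor series at
order $N$, we get
\[
2Q\varepsilon\leq\|\theta-\tilde\theta\|_{\D_\rho}
\leq Q\,|J(\theta)-J(\tilde\theta)|+Q\,4^{-N}.
\]
Hence $|J(\theta)-J(\tilde\theta)|\geq\varepsilon$.

By Lemma~\ref{coeff}, $J(\Theta_Q)$ lies in the image of a non-constant
polynomial map $\C^{q+1}\to\C^N$ of degree at most $2N$. The closure $Z$ of this
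image is an irreducible algebraic set of dimension $p$, with $1\leq p\leq q+1$.
Moreover, $\deg Z\leq(2N)^p$. Indeed, a generic affine subspace of codimension
$p$ meets the image in $\deg Z$ points, while its preimage has at most $(2N)^p$
irreducible components by B\'ezout's inequality.

Now let $\theta$ run through a subset of $\Theta_Q$ which is $\delta$-separated
on $\Gamma$. The balls $\mathbb B(J(\theta),\varepsilon/2)$ are pairwise
disjoint, centered on $Z$, and contained in $\mathbb B(0,2)$. By \eqref{lelong},
their number is at most
\[
(2N)^p(4/\varepsilon)^{2p}\leq(4/\varepsilon)^{3q+3}.
\]
The statement follows with $s=(3q+3)/\kappa$.
\end{proof}

\section{Holomorphic classes inside a smooth class}\label{nontrivial}

For an integer $m\geq1$, let $\mathcal U_m$ be the set of univalent maps
$\phi:\D_{1/m}\to\C$ such that $\phi(0)=0$ and $1/m\leq|\phi'(0)|\leq m$. This
set is compact for locally uniform convergence, and every element of $\Diff$ has
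a representative in some $\mathcal U_m$.

\begin{proposition}\label{key}
Let $(g_a)$ be a polynomial family and let $m\geq1$. The set of those
$\mu\in\mathcal B$ for which there exist $\phi\in\mathcal U_m$ and $a\in\C^q$
with $\phi\circ f_\mu=g_a\circ\phi$ near $0$ has empty interior in $\mathcal B$.
\end{proposition}

\begin{proof}
Suppose that this set has an interior point $\mu$. By density we can assume that
$\mu\in\mathcal E_0$. Choose $r_0<1/(3m)$ such that $\mu=0$ on $\D_{r_0}$, and
let $r$, $B$, $n_\pm$ be given by Lemma~\ref{discs}. Let $B'$ be the closed disc
with the same center as $B$ and half its radius. Set
\[
G:=\D_r\setminus\bigcup_{n=n_-}^{n_+}f^n(B'),\qquad\Gamma:=\de B.
\]
By Lemma~\ref{discs}(1), $G$ is obtained from $\D_r$ by removing finitely many
pairwise disjoint closed Jordan domains contained in $\D_r\setminus\{0\}$. Hence
$G$ is a domain, and it contains $0$ and $\Gamma$. Let $s$ be the exponent given
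by Proposition~\ref{entropy}, and fix an integer $d$ with $2d>s$.

Let $\beta\geq0$ be a non-zero function of class $C^{(M)}$ supported in $B'$.
For $1\leq j\leq d$, let $\sigma_j\in\mathcal E_0$ be the function which
Lemma~\ref{spread} associates with $\beta(z)\bar z^{\,j}$. For $t\in\C^d$ set
$\mu_t:=\mu+\sum_jt_j\sigma_j$. Then
\begin{equation}\label{mut}
\mu_t=0\ \text{ on }G,\qquad
\mu_t(z)=\beta(z)\sum_{j=1}^dt_j\bar z^{\,j}\ \text{ on }B.
\end{equation}

By assumption, for every small $t$ we can choose $\phi_t\in\mathcal U_m$ and
$a(t)\in\C^q$ such that $\phi_t\circ f_{\mu_t}=g_{a(t)}\circ\phi_t$ near $0$. No
regularity of this choice with respect to $t$ is needed. By \eqref{bilip},
$h_{\mu_t}(\D_r)\subset\D_{1/(2m)}$. Thus the maps
\[
\theta_t:=\phi_t\circ h_{\mu_t}
\]
are defined on $\D_r$, and they are bounded there, together with their first
derivatives, uniformly in $t$. They satisfy $\db\theta_t=\mu_t\,\de\theta_t$ on
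$\D_r$ and $\theta_t\circ f=g_{a(t)}\circ\theta_t$ near $0$. By \eqref{mut},
their restrictions to $G$ belong to $\Theta_Q$, for some $Q$ independent of $t$.

We claim that there are $c,\eta>0$ such that
\begin{equation}\label{lower}
\|\theta_u-\theta_t\|_\Gamma\geq c\,|u-t|\qquad\text{whenever }|t|,|u|\leq\eta.
\end{equation}
For every integer $k\geq0$, Stokes' theorem gives
\begin{equation}\label{stokes}
\begin{split}
\int_\Gamma(\theta_u-\theta_t)\,\theta_t^k\,d\theta_t
&=\int_B\theta_t^k\,d\theta_u\wedge d\theta_t\\
&=\int_B\theta_t^k\,\de\theta_u\,\de\theta_t\,(\mu_u-\mu_t)\,d\bar z\wedge dz,
\end{split}
\end{equation}
where $\theta_t^k$ is the $k$-th power of the function $\theta_t$. If
\eqref{lower} fails, there are sequences $t^i\neq u^i$ tending to $0$ such that
\[
\|\theta_{u^i}-\theta_{t^i}\|_\Gamma=o(|u^i-t^i|).
\]
Passing to a subsequence, we can assume that $(u^i-t^i)/|u^i-t^i|$ tends to a
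unit vector $\tau\in\C^d$, and that $\phi_{t^i}$ and $\phi_{u^i}$ converge in
$\mathcal U_m$. By Lemma~\ref{beltrami}, $\theta_{t^i}$ and $\theta_{u^i}$
converge uniformly on $\D_r$ together with their first derivatives. Since
$h_\mu$ is holomorphic on $\D_r$, the two limits are holomorphic and univalent
there. They agree on $\Gamma$, so they are the same map $\theta$.

We write \eqref{stokes} for $t=t^i$ and $u=u^i$, divide by $|u^i-t^i|$, and let
$i\to\infty$. The left-hand side tends to $0$. With
$P(z):=\sum_j\overline{\tau_j}z^j$, we obtain from \eqref{mut}
\[
\int_B\theta^k\,(\theta')^2\,\beta\,\overline P\;d\bar z\wedge dz=0
\qquad\text{for all }k\geq0.
\]
By Runge's theorem on the closed Jordan domain $\theta(B)$, the function
$P/(\theta')^2$ is a uniform limit on $B$ of polynomials in $\theta$. Hence the
integral of $\beta|P|^2$ over $B$ vanishes. This is impossible because
$P\not\equiv0$, and \eqref{lower} is proved.

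For small $\delta$, the ball $\{|t|\leq\eta\}$ contains at least
$c'\delta^{-2d}$ points at mutual distance at least $\delta/c$, where $c'>0$
does not depend on $\delta$. By \eqref{lower}, the corresponding maps $\theta_t$
are $\delta$-separated on $\Gamma$. Since $2d>s$, this contradicts
Proposition~\ref{entropy}.
\end{proof}

\begin{corollary}\label{meagre}
Let $\mathcal R$ be the set of pairs $(\mu,\nu)\in\mathcal B\times\mathcal B$
such that $f_\mu$ and $f_\nu$ are holomorphically conjugate. Let $\mathcal S$ be
the set of $\mu\in\mathcal B$ such that $f_\mu$ is holomorphically conjugate to
the germ of a rational map at a fixed point. Then $\mathcal R$ is meagre in
$\mathcal B\times\mathcal B$ and $\mathcal S$ is meagre in $\mathcal B$.
\end{corollary}

\begin{proof}
Let $\mathcal R_m$ be the set of pairs such that
$\phi\circ f_\mu=f_\nu\circ\phi$ near $0$ for some $\phi\in\mathcal U_m$. It is
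closed, since $\mathcal U_m$ is compact and the Taylor coefficients of $f_\mu$
depend continuously on $\mu$. For fixed $\nu$, Proposition~\ref{key}, applied to
the single germ $f_\nu$, shows that $\{\mu:(\mu,\nu)\in\mathcal R_m\}$ has empty
interior. So $\mathcal R_m$ is nowhere dense, and
$\mathcal R=\bigcup_m\mathcal R_m$.

A rational map with a fixed point of multiplier $\lambda$ takes the form
\eqref{rational} after a M\"obius conjugation. Hence $\mathcal S$ is the union,
over $l,m\geq1$, of the sets of those $\mu$ for which
$\phi\circ f_\mu=g_a\circ\phi$ with $\phi\in\mathcal U_m$, $g_a$ as in
\eqref{rational} and $|a|\leq m$. These sets are closed by compactness, and they
have empty interior by Proposition~\ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The quasianalytic case is Corollary~\ref{quasian}. Assume that $C^M$ is not
quasianalytic, and let $\mathcal V\subset\mathcal B$ be an open ball centered at
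$0$. Since $\mathcal E\neq\{0\}$ by Lemma~\ref{spread}, $\mathcal V$ is a Polish
space without isolated points. Mycielski's theorem \cite[Theorem~19.1]{Ke}
states that, given a meagre subset of the square of such a space, there is a
Cantor set no pair of distinct points of which belongs to that subset. By
Corollary~\ref{meagre}, we can apply it to the trace of
$\mathcal R\cup(\mathcal S\times\mathcal B)$ on $\mathcal V\times\mathcal V$.
Let $\mathcal K\subset\mathcal V$ be the resulting Cantor set, and let
$\mathcal C:=\{f_\mu:\mu\in\mathcal K\}$.

The maps $h_\mu$ give (1), and (3) holds because
$\mathcal K\cap\mathcal S=\emptyset$. Distinct points of $\mathcal K$ give germs
which are not holomorphically conjugate. They are not antiholomorphically
conjugate either, since both have multiplier $\lambda\neq\bar\lambda$. As they
are Cremer germs, Corollary~\ref{quasian} excludes real-analytic conjugacies as
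well. This proves (2). Finally, $f_\mu$ is as close to $f$ on $\D_{1/2}$ as we
wish if $\mathcal V$ is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rigid}]
Cremer germs are not smoothly rigid by Theorem~\ref{main}. Let now $f$ be any
other germ, and let $g\in\Diff$ be $C^\infty$ conjugate to $f$. The real
differentials at $0$ have the same eigenvalues. So, after replacing $g$ by
$z\mapsto\overline{g(\bar z)}$ if necessary, $g'(0)=f'(0)$.

If $|f'(0)|\neq1$, both germs are linearizable by Koenigs' theorem. If
$|f'(0)|=1$ and $f$ is linearizable, then $g$ has a bounded invariant
neighborhood of $0$ and is linearizable too. In the remaining case $f'(0)$ is a
root of unity and $f$ has infinite order. Then every $C^1$ conjugacy is
holomorphic or antiholomorphic by
\cite[Ch.~III, Th\'eor\`emes~5.1 and~5.2]{MR}.
\end{proof}

\section{Irrational saddles}\label{saddles}

An irrational saddle has exactly two separatrices, which are smooth and
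transverse. We take them as coordinate axes, divide a generator by a unit, and
linearize its restriction to $\{x=0\}$ by a change of the variable $y$. After
rescaling, the generator takes the {\sl prepared form}
\begin{equation}\label{prepared}
X=x\frac{\de}{\de x}-y\bigl(\alpha+xA(x,y)\bigr)\frac{\de}{\de y},
\end{equation}
with $A$ holomorphic and bounded on $\D_3\times\D_1$. Setting $x=e^s$, the
leaves outside $\{x=0\}$ are given by the solutions of
\begin{equation}\label{ode}
\frac{dy}{ds}=-y\bigl(\alpha+e^sA(e^s,y)\bigr).
\end{equation}
The {\sl holonomy} of $X$ is the germ $y(0)\mapsto y(2\pi i)$. Its multiplier is
$e^{-2\pi i\alpha}$. We use two known results.

\begin{theorem}\label{dictionary}
Let $\alpha>0$ be irrational.
\begin{enumerate}
\item {\rm(Mattei--Moussu \cite{MM})} The foliation generated by
\eqref{prepared} is holomorphically linearizable if and only if its holonomy is.
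\item {\rm(P\'erez-Marco--Yoccoz \cite{PMY})} Every element of $\Diff$ with
multiplier $e^{-2\pi i\alpha}$ is holomorphically conjugate to the holonomy of a
vector field of the form \eqref{prepared}.
\end{enumerate}
\end{theorem}

Mattei and Moussu extend a holomorphic conjugacy of holonomies along the leaves,
and cross $\{x=0\}$ by Riemann's extension theorem. We use the same extension
along the leaves for a smooth conjugacy. The last step is replaced by
Proposition~\ref{flatness} and elliptic regularity.

\begin{proposition}\label{extension}
Let $X$ and $\tilde X$ be of the form \eqref{prepared}, with the same $\alpha$.
Assume that their holonomies $f$ and $\tilde f$ are Cremer germs, and that
$h\circ f=\tilde f\circ h$ for an orientation preserving germ of $C^\infty$
diffeomorphism $h$. Then there is a germ of $C^\infty$ diffeomorphism
$H(x,y)=(x,\eta(x,y))$ of $(\C^2,0)$ which conjugates the complex-time flows of
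$X$ and $\tilde X$.
\end{proposition}

\begin{proof}
Let $\Sigma:=\{s\in\C:\Re s<1,\ |\Im s|<8\}$. The integral of
$|e^\sigma|\,|d\sigma|$ over the segment $[0,s]$ is bounded independently of
$s\in\Sigma$. By \eqref{ode}, there is therefore $C_1\geq1$ such that, along a
solution defined on part of this segment, $|e^{\alpha\sigma}y(\sigma)|$ varies
at most by the factor $C_1$. On the segment we have $\Re\sigma\geq\Re s-1$. Fix
$\varepsilon>0$ with $C_1e^\alpha\varepsilon<1/2$. If
$|e^{\alpha\sigma}y(\sigma)|<\varepsilon|e^{\alpha s}|$ at one end of the
segment, then the solution continues to the other end and satisfies $|y|<1/2$.

Let $Y(s,u)$ be the value at $s$ of the solution equal to $u$ at $0$. Let
$U(s,y)$ be the value at $0$ of the solution equal to $y$ at $s$. These
functions are holomorphic and bounded on
\[
\{s\in\Sigma,\ |u|<\varepsilon|e^{\alpha s}|\}\qquad\text{and}\qquad
\{s\in\Sigma,\ |y|<\varepsilon\},
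\]
respectively, and
\begin{equation}\label{YU}
|Y(s,u)|\leq C_1|e^{-\alpha s}u|,\qquad|U(s,y)|\leq C_1|e^{\alpha s}y|.
\end{equation}
For fixed $s$, they are inverse to each other. Define $\tilde Y$ and $\tilde U$
in the same way for $\tilde X$, with common constants. Since $h(u)=O(|u|)$, by
\eqref{YU} there is $\varepsilon'>0$ such that
\[
\eta:=\tilde Y\bigl(s,h(U(s,y))\bigr)
\]
is defined and smooth for $s\in\Sigma$ and $|y|<\varepsilon'$, and satisfies
$|\eta|\leq C_2|y|$. We take $\varepsilon'$ so small that
\begin{equation}\label{room}
|h(U(s,y))|\leq\tfrac12\varepsilon e^{-\alpha}|e^{\alpha s}|,
\qquad\varepsilon'\leq\varepsilon/2.
\end{equation}

Equation \eqref{ode} is $2\pi i$-periodic. Hence, if $s$ and $s+2\pi i$ belong
to $\Sigma$,
\[
U(s+2\pi i,y)=f^{-1}(U(s,y)),\qquad
\tilde Y(s+2\pi i,u)=\tilde Y(s,\tilde f(u)).
\]
These identities hold for $y$ and $u$ near $0$. By analytic continuation they
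hold whenever $|y|$ and $|e^{-\alpha s}u|$ are smaller than a constant
independent of $s$. Since $\tilde f\circ h\circ f^{-1}=h$, the function $\eta$
is $2\pi i$-periodic in $s$, after decreasing $\varepsilon'$ if necessary. So it
defines a bounded smooth function $\eta(x,y)$ on
$(\D_1\setminus\{0\})\times\D_{\varepsilon'}$. In the local coordinates $(s,U)$
and $(s,\tilde U)$, both flows are translations in $s$, while $H=(x,\eta)$ is
the map $(s,u)\mapsto(s,h(u))$. Thus $H$ conjugates the flows outside $\{x=0\}$.

We now extend $\eta$ across $\{x=0\}$. From here on, $\db\eta$ denotes the
$(0,1)$-part of $d\eta$. Since $\tilde Y$ and $U$ are holomorphic,
\begin{equation}\label{dbar}
\db\eta=\frac{\de\tilde Y}{\de u}\bigl(s,h(U)\bigr)\,
\frac{\de h}{\de\bar u}(U)\;\overline{dU}.
\end{equation}
Every $x\in\D_1\setminus\{0\}$ has a logarithm $s$ with $\Re s<0$ and
$|\Im s|\leq\pi$. At such points we have the following bounds.
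\begin{itemize}
\item Each derivative of $h$ is bounded. By Cauchy's estimates, so is each
derivative of $U$ with respect to $(s,y)$.
\item By \eqref{room}, $\tilde Y$ is holomorphic and bounded on the polydisc of
center $(s,h(U))$ and radii $1$ and $\frac12\varepsilon e^{-\alpha}|x|^\alpha$.
Hence its derivatives of order $j$ at the center are $O(|x|^{-\alpha j})$.
\item The derivative of order $j\geq1$ of $s=\log x$ is $O(|x|^{-j})$.
\item By Proposition~\ref{flatness} and \eqref{YU}, $\de h/\de\bar u$ and each
of its derivatives, evaluated at $U$, are $O(|x|^N)$ for every $N$.
\end{itemize}
Any derivative with respect to $x,\bar x,y,\bar y$ of a coefficient of
\eqref{dbar} is a finite sum of products of such factors and their conjugates,
and each product contains a factor of the last kind. So it is $O(|x|^N)$ for
every $N$, uniformly in $y$. Therefore $\db\eta$, extended by zero, is a smooth
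$(0,1)$-form $\omega$ on $\D_1\times\D_{\varepsilon'}$.

Let $\chi$ be a smooth function on $\C$ which vanishes near $0$ and equals $1$
outside $\D_1$, and set $\chi_\delta(x):=\chi(x/\delta)$. Then
$\db(\chi_\delta\eta)=\chi_\delta\omega+\eta\,\db\chi_\delta$. Since $\eta$ is
bounded, the last term has $L^1$ norm $O(\delta)$. Letting $\delta\to0$, we get
$\db\eta=\omega$ on the whole bidisc in the sense of distributions. In
particular the Laplacian of $\eta$ is smooth. By Weyl's lemma, $\eta$ extends to
a $C^\infty$ function on the bidisc, and $\eta(0,0)=0$ because
$|\eta|\leq C_2|y|$.

The same construction, applied to $h^{-1}$, gives a smooth germ which is inverse
to $H$ outside $\{x=0\}$, hence everywhere near the origin. So $H$ is a germ of
$C^\infty$ diffeomorphism, and by continuity it conjugates the flows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainsaddle}]
Let $X$ be a generator of $\mathcal F$ in prepared form. By
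Theorem~\ref{dictionary}(1), its holonomy $f$ is a Cremer germ. Let $\mathcal C$
be the set given by Theorem~\ref{main} for any non-quasianalytic class. Each
$g\in\mathcal C$ has the same multiplier as $f$. By Theorem~\ref{dictionary}(2),
there is a vector field $X_g$ of the form \eqref{prepared}, with the same
$\alpha$, whose holonomy is holomorphically conjugate to $g$. By
Proposition~\ref{extension}, the flows of $X$ and $X_g$ are $C^\infty$
conjugate. Let $\mathcal F_g$ be the foliation generated by $X_g$.

Holomorphic and antiholomorphic maps are real-analytic. So it is enough to show
that, for each $g_0\in\mathcal C$, only finitely many $\mathcal F_g$ are
real-analytically equivalent to $\mathcal F_{g_0}$.

Let $\Phi$ be a real-analytic equivalence from $\mathcal F_g$ to
$\mathcal F_{g_0}$. The image of $\{y=0\}$ is a smooth real surface which,
outside the origin, lies in a leaf. By continuity all its tangent planes are
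complex lines. Hence it is an invariant holomorphic curve, that is, one of the
two separatrices. Composing $\Phi$ with the projection along the leaves onto a
holomorphic transversal, we obtain a real-analytic conjugacy between $g$ and
either the holonomy of that separatrix of $\mathcal F_{g_0}$ or its inverse. By
Corollary~\ref{quasian}, this conjugacy is holomorphic or antiholomorphic.
Therefore $g$ lies in one of at most eight holomorphic conjugacy classes
determined by $g_0$. Each of these contains at most one element of $\mathcal C$.
\end{proof}

\begin{remark}
A saddle induces a real flow on small spheres, for which the trace of a
separatrix is a closed orbit. The return map of this orbit is real-analytically
conjugate to the holonomy. Ito and Sc\'ardua \cite{IS} prove that, for saddles
with the same eigenvalues, an orientation preserving real-analytic orbital
equivalence near this closed orbit forces holomorphic equivalence, and that
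$C^1$ regularity suffices in the resonant case. Flows with smoothly conjugate
return maps are smoothly orbitally equivalent near the closed orbit. Hence the
saddles $\mathcal F_g$ show that, in the non-resonant case, their hypothesis
cannot be weakened from real-analytic to $C^\infty$.
\end{remark}

\end{document}
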